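\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\Ad}{Ad}

\title[$L^q$-norm bounds on arithmetic $3$-manifolds]{$L^q$-norm bounds on arithmetic hyperbolic $3$-manifolds via decoupling and the Shimura lift}
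\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $L^2$-normalized Hecke--Maass form $\psi$ with spectral parameter $\la$ on a compact congruence hyperbolic $3$-manifold satisfies $\|\psi\|_{L^4}\lesssim_\e\la^{\frac16+\e}$. Here $4$ is the critical exponent, and Sogge's local bound is $\la^{\frac14}$. The same estimate holds for the $L^2$-norm of $\psi$ on any totally geodesic unit disc. Both norms are bounded by the fourth root of the largest central value in a family of standard $\GL(2)$ $L$-functions, so the Lindel\"of hypothesis in degree two gives the optimal bound $\la^\e$. The unconditional exponent comes from the Weyl bound at a complex place, which we also prove.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with exactly one complex place, and let $D$ be a quaternion division algebra over $F$ that is ramified at every real place. Let $X$ be a congruence quotient of $\mathbb H^3$ attached to $D^\times/F^\times$, as in Section \ref{sec:setup}. This paper bounds Hecke--Maass forms on $X$ at the critical exponent $q=4$. We remove a third of the local exponent unconditionally, and all of it under the Lindel\"of hypothesis for $\GL(2)$.

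\subsection{Local bounds for Laplace eigenfunctions}
Let $e_\la$ be an $L^2$-normalized eigenfunction of frequency $\la$ on a compact Riemannian $3$-manifold. Sogge \cite{Sog} proved that
\begin{equation}\label{sogge}
\|e_\la\|_{L^q}\lesssim\la^{\delta(q)},\qquad
\delta(q)=\begin{cases}\frac12-\frac1q,&2\le q\le4,\\ 1-\frac3q,&4\le q\le\infty.\end{cases}
\end{equation}
For a surface $Y$, Burq, G\'erard and Tzvetkov \cite{BGT} proved that $\|e_\la\|_{L^2(Y)}\lesssim\la^{\frac14}$. These bounds are attained on the sphere. At $q=4$, concentration at a point and concentration on a geodesic both saturate \eqref{sogge}, so an improvement there has to exclude both. In nonpositive curvature the known gains at this exponent are powers of $\log\la$; see Blair--Sogge \cite{BS} and Huang--Sogge \cite{HS}.

\subsection{Bounds for Hecke--Maass forms}
On arithmetic surfaces, Iwaniec and Sarnak \cite{IS} used amplification to save a power in the sup-norm, and conjectured that all $L^q$-norms are $O_\e(\la^\e)$. Ki \cite{Ki} proved this for $q\le4$ on the modular surface. At the critical exponent $q=6$ of a compact surface, the local exponent $\frac16$ was lowered to $\frac{26}{171}$ by Humphries and Khan \cite{HK}, and to $\frac5{36}$ by Hou and Huang \cite{HH}. The latter paper proposes the critical exponent in dimension three as a further problem.

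Now let $\psi$ be an $L^2$-normalized Hecke--Maass form on $X$, with $\Delta\psi+(1+\la^2)\psi=0$ and $\la$ large. In dimension three the sup-norm can be as large as $\la^{\frac12}$, by Rudnick and Sarnak \cite{RS}; for upper bounds in a noncompact case, see \cite{BHM}. A peak of that size affects only $q>6$, and one still expects $\|\psi\|_{L^4}\lesssim_\e\la^\e$.

Using amplification, Hou \cite{Hou} proved
\begin{equation}\label{hou}
\|\psi\|_{L^2(Y)}\lesssim_\e\la^{\frac14-\frac1{1220}+\e},\qquad \|\psi\|_{L^2(\mathcal T)}\lesssim_\e\la^{-\frac1{20}+\e}.
\end{equation}
Here and below, $Y$ is an immersed totally geodesic disc of radius one, and $\mathcal T$ is the $\la^{-1/2}$-neighborhood of a unit geodesic segment. The tube estimate saves a power for $2<q<4$; for instance, Qian \cite{Qia} deduces $\|\psi\|_{L^{10/3}}\lesssim_\e\la^{\frac9{50}+\e}$. These savings vanish at $q=4$.

Our main result is the following.

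\begin{theorem}\label{main}
Let $\psi$ be an $L^2$-normalized Hecke--Maass form on $X$ with spectral parameter $\la\gg1$. Then, uniformly in $Y$,
\[
\|\psi\|_{L^4(X)}+\|\psi\|_{L^2(Y)}\lesssim_\e\la^{\frac14-\frac1{12}+\e}.
\]
\end{theorem}

The inequalities of H\"older and Bernstein then give a saving for every $q>2$.

\begin{corollary}
We have $\|\psi\|_{L^q(X)}\lesssim_\e\la^{\frac23\delta(q)+\e}$ for $2\le q\le4$, and $\|\psi\|_{L^q(X)}\lesssim_\e\la^{\delta(q)-\frac1{12}+\e}$ for $q\ge4$. Moreover, $\|\psi\|_{L^2(\mathcal T)}\lesssim_\e\la^{-\frac1{12}+\e}$.
\end{corollary}

Theorem \ref{main} follows from a more precise statement. Put
\[
\fL(\la)=1+\max_\sigma|L(\tfrac12,\sigma)|.
\]
The maximum is over the automorphic representations of $D^\times/F^\times$ at the level of $X$ whose parameter at the complex place satisfies $\la/2\le|\nu_\sigma|\le2\la$. The $L$-function is the standard one, of degree two over $F$, and its analytic conductor is $\sim\la^4$.

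\begin{theorem}\label{transfer}
With $\psi$ and $Y$ as above,
\[
\|\psi\|_{L^4(X)}+\|\psi\|_{L^2(Y)}\lesssim_\e\la^\e\,\fL(\la)^{\frac14}.
\]
In particular, the Lindel\"of hypothesis for $L(\frac12,\sigma)$ implies that both norms are $O_\e(\la^\e)$.
\end{theorem}

Thus the convexity bound $\fL(\la)\lesssim\la^{1+\e}$ corresponds to the local estimates, and the Lindel\"of hypothesis to the optimal ones. The optimal estimates remain conditional. The usual route to the $L^4$-norm, through the triple product formula, involves $L$-functions of degree eight.

\subsection{Proof strategy}
The proof has three steps, none of which uses amplification.

As in \cite{HH}, the first step is a microlocal reduction that needs no arithmetic. The eigenfunction $\psi$ generates a principal series representation of $G=\PGL(2,\C)$, which we realize on $L^2(\C)$. Each Schwartz function $v$ on $\C$ then gives a function $\psi_v$ on the frame bundle of $X$. Up to a translation by the geodesic flow, $\psi_v$ records the normalized coefficients of $\psi$ against Gaussian beams. For a bounded set $\cB\subset\cS(\C)$, put
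\[
\psi^*_\cB(g)=\sup_{v\in\cB}|\psi_v(g)|.
\]

\begin{theorem}\label{thm:dec}
There is a bounded set $\cB\subset\cS(\C)$ with the following property. If $\psi$ is an $L^2$-normalized Laplace eigenfunction with spectral parameter $\la\gg1$ on any compact quotient $\Gamma\backslash\mathbb H^3$, then
\[
\|\psi\|_{L^4(\Gamma\backslash\mathbb H^3)}+\|\psi\|_{L^2(Y)}\lesssim_\e\la^\e\|\psi_\cB^*\|_{L^4(\Gamma\backslash G)}+1.
\]
\end{theorem}

We prove this in Section \ref{sec:dec}. We extend $\psi$ to a solution of the wave equation on $\R^4$ and apply the cone decoupling theorem of Bourgain and Demeter \cite{BD}. For related microlocal decoupling inequalities, see \cite{ILX}.

\begin{theorem}\label{thm:theta}
If $\psi$ is as in Theorem \ref{main} and $\cB\subset\cS(\C)$ is bounded, then
\[
\|\psi^*_\cB\|_{L^4}^4\lesssim_{\cB,\e}\la^\e\fL(\la).
\]
\end{theorem}

The closest earlier result is that of Blomer, Khan and Young \cite{BKY}, who bounded the fourth moment of a holomorphic eigenform of weight $k$ by $k^{\frac13+\e}$. They factor the triple product $L$-function, average the factor of degree six, and apply the Weyl bound to the factor of degree two. We follow the same plan with periods in place of moments. In Section \ref{sec:theta} we write $\psi_v^2$ as a sum of Shimura lifts of products $f\theta$, where $f$ lies in the Jacquet--Langlands transfer of $\psi$ and the unary theta series $\theta$ does not depend on $\la$. For holomorphic forms, an identity of this kind goes back to Selberg \cite{Cip}. The factorization of the theta kernel and the use of the Rallis inner product formula follow Nelson's work on quantum variance \cite{Nel}. Theta kernels were applied to sup-norms in \cite{KS}.

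\begin{theorem}\label{thm:weyl}
Let $\sigma$ be a cuspidal automorphic representation of $\PGL(2)$ over $F$. Suppose that its finite conductor divides a fixed ideal, and that its components at the real places lie in a fixed finite set. Then
\[
L(\tfrac12,\sigma)\lesssim_\e(1+|\nu_\sigma|)^{\frac23+\e}.
\]
\end{theorem}

This is the Weyl bound in the spectral aspect at a complex place. Over $\mathbb Q$ the Weyl bound is due to Ivi\'c \cite{Ivi} and Jutila \cite{Jut}. See \cite{WX} for totally real fields, \cite{GLQ} for twists of a fixed form over imaginary quadratic fields, and \cite{MV} for subconvexity in general. Our proof, in Section \ref{sec:weyl}, uses test vectors of the kind introduced by Bernstein and Reznikov \cite{BR} and by Blomer, Jana and Nelson \cite{BJN}. We estimate the resulting product of Eisenstein series by an elementary spacing argument.

\begin{proof}[Proof of Theorems \ref{main} and \ref{transfer}]
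Theorems \ref{thm:dec} and \ref{thm:theta} give Theorem \ref{transfer}. Applying Theorem \ref{thm:weyl} to the Jacquet--Langlands transfers gives $\fL(\la)\lesssim_\e\la^{\frac23+\e}$, and Theorem \ref{main} follows.
\end{proof}

\subsection{Notation}
We write $A\lesssim B$ for $|A|\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on $X$ and $\e$. A quantity is \emph{negligible} if it is $O_N(\la^{-N})$ for all $N$; in Section \ref{sec:weyl} the large parameter is $T$. Bounded sets of test functions never depend on the large parameter.

On $\C$ we use the ordinary absolute value and the character $e(z)=\exp(2\pi i(z+\bar z))$. The measure $dz$ is self-dual, $d^\times z=dz/|z|^2$, and $\hat v(y)=\int v(x)e(-xy)\,dx$. We also write $e$ for the standard character of $\A/F$ and its components, where $\A$ is the adele ring of $F$. The idelic norm is $|\cdot|_\A$. For a group $\mathbf H$ over $F$, we put $[\mathbf H]=\mathbf H(F)\backslash\mathbf H(\A)$. Finally,
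\[
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bar n(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \iota=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]

\section{Reduction to microlocal lifts}\label{sec:dec}

In this section we prove Theorem \ref{thm:dec}. We write $\mathbb H^3=G/K$ with $K=\mathrm{PU}(2)$.

\subsection{The principal series}
Put $s=1+i\la$. Let $\pi_\la$ be the representation of $G$ on functions $v$ on $\C^2\setminus\{0\}$ satisfying $v(zu)=|z|^{-2s}v(u)$, with action $\pi_\la(g)v(u)=|\det g|^sv(ug)$. We abbreviate $v(1,x)$ to $v(x)$. The $L^2(\C)$-norm is invariant, Schwartz functions of $x$ are smooth vectors, and
\begin{equation}\label{line}
\pi_\la(n(b))v(x)=v(x+b),\qquad \pi_\la(a(y))v(x)=|y|^{-s}v(x/y).
\end{equation}
Let $v_0(u)=c_0(uu^*)^{-s}$ be the spherical unit vector, where $c_0>0$ is an absolute constant. There is an equivariant isometry $v\mapsto\psi_v$ from $\pi_\la$ into $L^2(\Gamma\backslash G)$ with $\psi_{v_0}=\psi$. The Lie algebra acts on $v|_{S^3}$ by first order operators with coefficients $O(\la)$. Hence the Sobolev inequality on $\Gamma\backslash G$ gives
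\begin{equation}\label{sob}
\|\psi_v\|_{L^\infty}\lesssim\la^4\|v\|_{C^4(S^3)}.
\end{equation}

\subsection{Decomposition into beams}
We identify Hermitian $2\times2$ matrices $Z$ with points $(Z_0,Z')\in\R\times\R^3$ so that
\[
uZu^*=Z_0+Z'\cdot\omega(u)\qquad\text{for }uu^*=1,
\]
where $\omega$ is the usual identification of $\mathbb P^1(\C)$ with $S^2$. We order the coordinates so that $Z$ is real exactly when $Z_3=0$. For a positive matrix $Z=hh^*$, put
\[
v_Z(u)=c_0(uZu^*)^{-s},\qquad\text{so that}\quad v_Z=|\det h|^{-s}\pi_\la(h)v_0.
\]

Fix $\eta\in C_c^\infty(\R^4)$ with small support, equal to $1$ near the identity matrix. Cover $S^2$ by $O(\la)$ boundedly overlapping caps $\theta$ of radius $\la^{-1/2}$, with centers $\omega_\theta$. Let $\{\chi_\theta\}$ be a partition of unity adapted to them. Given $g_0\in G$, define
\[
\cF_\theta(Z)=\eta(Z)\,\psi_{\chi_\theta v_Z}(g_0),\qquad \cF(Z)=\sum_\theta\cF_\theta(Z)=\eta(Z)|\det h|^{-s}\psi(g_0h).
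\]

\begin{lemma}\label{beams}
Fix $\e>0$.
\begin{enumerate}
\item[(a)] Up to a function that is negligible in every Schwartz seminorm, $\cF_\theta$ has Fourier support in the $\la^\e$-neighborhood of $\{-r(1,\omega):\la/2\le r\le2\la,\ \omega\in\theta\}$.
\item[(b)] There is an absolute bounded set $\cB\subset\cS(\C)$ such that, after a suitable rotation of the partition,
\[
\sum_\theta\|\cF_\theta\|_{L^4(\R^4)}^4\lesssim\la^{-1}\|\psi_\cB^*\|_{L^4(\Gamma\backslash G)}^4.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of $\cF_\theta$ at $\Xi$ is $\psi_{\chi_\theta V}(g_0)$, where, for unit vectors $u$,
\[
V(u)=c_0\int\eta(Z)\,\bigl(Z\cdot(1,\omega(u))\bigr)^{-1-i\la}e^{-iZ\cdot\Xi}\,dZ.
\]
The middle factor is constant in the three directions orthogonal to $(1,\omega(u))$. Its phase has gradient $-r(1,\omega(u))$ with $r$ close to $\la$. Suppose that $\Xi$ is at distance at least $\la^\e/2$ from the set in (a), and that $\omega(u)\in\theta$. Integration by parts shows that $V$ and its derivatives in $u$ and $\Xi$ are $O_N((\la+|\Xi|)^{-N})$. By \eqref{sob}, this proves (a).

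For (b), choose $h$ with $hh^*=Z$ so that $u\mapsto uh$ carries $\omega_\theta$ to $[1:0]$. Then $\chi_\theta v_Z=|\det h|^{-s}\pi_\la(h)(\chi'v_0)$, where $\chi'$ is a bump function adapted to $|x|\lesssim\la^{-1/2}$. By \eqref{line},
\[
\chi'v_0=\la^{-s/2}\pi_\la(a(\la^{-1/2}))v,\qquad v(x)=c_0\,\chi'(\la^{-1/2}x)\bigl(1+|x|^2/\la\bigr)^{-1-i\la}.
\]
These functions $v$ lie in a fixed bounded set $\cB\subset C_c^\infty(\C)$, which we take to be rotation invariant. Therefore
\[
|\cF_\theta(Z)|\lesssim\la^{-1/2}\psi_\cB^*\bigl(g_0h\,a(\la^{-1/2})\bigr).
\]
The function $\psi^*_\cB$ is right invariant under the diagonal subgroup $M$ of $K$, and $(Z,\omega_\theta)\mapsto(\det Z,hM)$ is a diffeomorphism onto $\R_{>0}\times G/M$. If we rotate the partition at random, each $\omega_\theta$ is uniformly distributed on $S^2$. So the mean of $\|\cF_\theta\|_4^4$ is $O(\la^{-2}\|\psi_\cB^*\|_4^4)$. Summing over $\theta$ proves (b).
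\end{proof}

\subsection{Proof of Theorem \ref{thm:dec}}
The real positive matrices define a totally geodesic plane in $\mathbb H^3$. We can cover $\Gamma\backslash\mathbb H^3$ and $Y$ by $O(1)$ small balls and discs. It therefore suffices to bound $\|\cF\|_{L^4(\R^4)}$ and $\|\cF\|_{L^2(Z_3=0)}$, uniformly in $g_0$. We omit negligible errors.

Theorem 1.2 of \cite{BD} concerns functions with Fourier support in the $\delta$-neighborhood of the truncated light cone in $\R^4$. It states that they satisfy $\ell^2$ decoupling in $L^4$ into sectors of aperture $\delta^{1/2}$, with constant $O_\e(\delta^{-\e})$. We rescale by $\la$, take $\delta=\la^{\e-1}$, and split the caps into $\la^{O(\e)}$ well separated families. By Lemma \ref{beams},
\[
\|\cF\|_4^4\lesssim\la^{O(\e)}\Bigl(\sum_\theta\|\cF_\theta\|_4^2\Bigr)^2\lesssim\la^{1+O(\e)}\sum_\theta\|\cF_\theta\|_4^4\lesssim\la^{O(\e)}\|\psi_\cB^*\|_4^4.
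\]

Next we restrict to $Z_3=0$. A frequency of the restriction of $\cF_\theta$ determines $(\omega_1,\omega_2)$ to within $O(\la^{\e-1})$, and hence $|\omega_3|$ to within $O(\la^{\e-1/2})$. So these Fourier supports overlap at most $\la^{O(\e)}$ times.

Put $d_\theta=\max(|\omega_{\theta,3}|,\la^{-1/2})$. Let $m=(1,-\omega_\theta)$ if $|\omega_{\theta,3}|\ge\la^{-1/2}$, and let $m=(0,0,0,\la^{-1/2})$ otherwise. Then $|m_3|=d_\theta$, and $|m\cdot\Xi|\lesssim\la^\e$ on the Fourier support of $\cF_\theta$. Bernstein's inequality on lines parallel to $m$ gives
\[
\|\cF_\theta\|_{L^4(Z_3=0)}^4\lesssim\la^\e d_\theta^{-1}\|\cF_\theta\|_{L^4(\R^4)}^4.
\]
Since $\cF_\theta$ has bounded support and $\sum_\theta d_\theta^{-1}\lesssim\la\log\la$, we obtain
\[
\|\cF\|_{L^2(Z_3=0)}^2\lesssim\la^{O(\e)}\sum_\theta d_\theta^{-1/2}\|\cF_\theta\|_4^2\lesssim\la^{O(\e)}\Bigl(\la\sum_\theta\|\cF_\theta\|_4^4\Bigr)^{1/2}\lesssim\la^{O(\e)}\|\psi^*_\cB\|_4^2.
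\]
This completes the proof. \qed

\section{The \texorpdfstring{$L^4$}{L4}-norm of microlocal lifts}\label{sec:theta}

In this section we prove Theorem \ref{thm:theta}.

\subsection{Hecke--Maass forms}\label{sec:setup}

\subsubsection{The quotient $X$}
Let $w$ be the complex place of $F$, and let $\bG$ be the algebraic group $D^\times/F^\times$, so that $\bG(F_w)=G$. Other places are denoted by $p$. Let $J=\prod_{p\ne w}J_p$ be a compact open subgroup away from $w$; in particular, $J_p=\bG(F_p)$ for real $p$. We put $X=[\bG]/KJ$. This is a finite union of compact quotients $\Gamma\backslash\mathbb H^3$, which are manifolds when $J$ is small enough.

Let $S$ be a finite set of places. We require it to contain the infinite places, the places above $2$, and those where $F$ or $D$ is ramified or $J_p\ne\PGL(2,\mathcal O_p)$. A Hecke--Maass form on $X$ is a joint eigenfunction of $\Delta$ and the Hecke operators outside $S$. By strong multiplicity one, $\psi$ lies in a single automorphic representation $\pi=\bar\pi$, with $\pi_w=\pi_\la$. Thus $\psi_v=v\otimes\xi$ for a unit vector $\xi$ fixed by $J$.

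\subsubsection{The complex place}
The unitary principal series of $G$ are induced from the characters $(y/|y|)^m|y|^{2it}$, with $m\in\mathbb Z$ and $t\in\R$. We call $\nu=m/2+it$ the parameter; it is defined up to sign. The Plancherel measure is a constant times $\sum_m|\nu|^2dt$.

Let $\mathsf e,\mathsf h,\mathsf f$ be the holomorphic derivatives of $n(b),a(y),\bar n(c)$ at the identity. The Casimir operator $\Omega=\mathsf h^2-\mathsf h+\mathsf{ef}$ acts by $\nu^2-\frac14$. On the remaining irreducible unitary representations it is bounded.

The Kirillov model is $L^2(\C^\times,d^\times y)$, with $n(b)W(y)=e(by)W(y)$ and $a(t)W(y)=W(ty)$. Its smooth vectors include $C_c^\infty(\C^\times)$, and
\begin{equation}\label{kir}
\mathsf e=2\pi iy,\qquad\mathsf h=y\partial_y,\qquad\mathsf f=\frac{\nu^2-(y\partial_y-\frac12)^2}{2\pi iy}.
\end{equation}
For the antiholomorphic derivatives, replace $y,\nu$ by $\bar y,\bar\nu$. The invariant bilinear form is $(W,W')=\int W(y)W'(-y)\,d^\times y$. The Kirillov function of $v\in\pi_\la$ is $W_v(y)=|y|^{1-i\la}\hat v(y)$.

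\subsubsection{Cusp forms on $\PGL(2)$}
Let $\varpi$ be as in Theorem \ref{thm:weyl}, unramified outside $S$, with $|\nu_\varpi|\le T$ and $T\ge2$. Its local exponents are at most $\frac14$ by \cite{GJ}. Write $W_f$ for the Whittaker function of $f\in\varpi$. If $f,f'$ are spherical outside $S$, then Rankin--Selberg theory gives
\begin{equation}\label{inner}
\langle f',f\rangle=c_S\,L^S(1,\Ad\varpi)\int_{F_S^\times}W_{f'}(a(y))\overline{W_f(a(y))}\,d^\times y,
\end{equation}
with $c_S>0$ independent of $\varpi$. We also use the standard bounds
\begin{equation}\label{edge}
L^S(1,\Ad\varpi)\gtrsim_\e T^{-\e},\qquad L^S(1+\e,\varpi\times\varpi)\lesssim_\e T^\e;
\end{equation}
see \cite{HL,Li,MV}.

For finite $p\in S$, let $\rho_p=1_{\mathcal O_p^\times}$. At each infinite place, including $w$, fix a nonzero, nonnegative $\rho_p\in C_c^\infty(F_p^\times)$. We call $f\in\varpi$ \emph{standard} if it is spherical outside $S$ and
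\[
W_f(a(y))=W(y_w)\prod_{p\in S\setminus\{w\}}\rho_p(y_p)\qquad(y\in F_S^\times).
\]
Here we require that $\|W\|\lesssim1$ and that each Sobolev norm of $W$ is $T^{O(1)}$. The vector $1_{\mathcal O_p^\times}$ is a combination of at most three fixed translates of the newvector, so standard vectors have bounded level.

For $u\in\A^2$, put $H(u)=\prod\|u\|_p$, the product being over all places. We use the maximum norm at finite places, the Euclidean norm at real places, and its square at $w$. For a line $\ell=Fu\subset F^2$, put
\[
H_\ell(g)=H(ug)|\det g|_\A^{-1/2},\qquad\htt(g)=\max_\ell H_\ell(g)^{-2}.
\]
By reduction theory, $\htt\gtrsim1$, and $\{\htt\ge R\}$ has volume $O(R^{-1})$ in $[\PGL(2)]$.

\begin{lemma}\label{cusp}
If $f$ is standard, then $\int|f|^2\htt\lesssim_\e T^\e$ and $\int|f|^2\htt^3\lesssim T^{O(1)}$.
\end{lemma}

\begin{proof}
For $b>1$, we bound $\htt^b$ by the Eisenstein series $\sum_\ell H_\ell^{-2b}$ and unfold. This gives
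\[
\int|f|^2\htt^b\lesssim L^S(b,\varpi\times\varpi)\,\sup_k\int_{F_S^\times}|W_f(a(y)k)|^2|y|_\A^{b-1}\,d^\times y,
\]
where $k$ runs over the maximal compact subgroup at $S$. The factors away from $w$ are $O(1)$, by unitarity and the bounded level. At $w$, the integral is $O(1)$ for $b=1$. It is $T^{O(1)}$ for $b=3$, because multiplication by $y$ belongs to the Lie algebra. By H\"older's inequality it is $T^{O(\e)}$ for $b=1+\e$. Now apply \eqref{edge}.
\end{proof}

\subsection{The square of a microlocal lift}
Until the last step of the proof, we assume that $\hat v$ lies in a bounded subset of $C_c^\infty(\C^\times)$.

\begin{lemma}\label{spectrum}
Let $U$ be the projection of $\psi_v^2$ to the sum of the automorphic representations $\sigma$ with $\la/2\le|\nu_\sigma|\le2\la$. Then $\|\psi_v^2-U\|_2$ is negligible.
\end{lemma}

\begin{proof}
On $\pi_\la$ we have $\mathsf e=\partial_x$, $\mathsf h=-x\partial_x-s/2$ and $\mathsf f=-x^2\partial_x-sx$. On $\pi_\la\otimes\pi_\la$ it follows that $\Omega+\la^2=\la P_1+P_0$, where $P_0,P_1$ are differential operators with polynomial coefficients that do not depend on $\la$. So \eqref{sob} gives $\|(\Omega+\la^2)^k\psi_v^2\|_2\lesssim_k\la^{k+8}$ for every $k$. On every representation that we have omitted, $|\Omega+\la^2|\gtrsim\la^2$.
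\end{proof}

Next we write $\psi_v\otimes\psi_v$ as the kernel of a convolution operator. For $x\in D_S$, let $c(x)$ be the lower left entry of the matrix $x_w$.

\begin{lemma}\label{rankone}
There are a number $\cJ$ with $|\cJ|\sim\la^{-1}$ and a function
\[
k(x)=|c(x)|^{-2i\la}|\det x_w|^{i\la}k_0(x)
\]
such that, for every $\phi\in\pi$ that is spherical outside $S$,
\[
\int_{D_S^\times}k(x)\pi(x)\phi\,d^\times x=\cJ\,\Bigl(\int_{[\bG]}\phi\,\psi_v\Bigr)\psi_v.
\]
The function $k_0$ lies in a bounded subset of $\cS(D_S)$. On its support, $c(x)$ and $\nrd(x)$ stay in fixed compact subsets of $\C^\times$ and $F_S^\times$.
\end{lemma}

\begin{proof}
The bilinear form $\int\phi\phi'$ is the product of $(\cdot,\cdot)$ at $w$ and a form of norm one at the other places. So we may treat $w$ separately. At a real place $\pi_p$ is trivial, and any bump function of integral one will do.

At the finite places in $S$, we have to represent an operator of norm one on the $J$-fixed vectors. The possible $\pi_p$ consist of finitely many discrete series and finitely many compact families of irreducible principal series, by the bound $\frac14$ on the exponents. By Burnside's theorem, the Hecke algebra of $J_p$ maps onto $\operatorname{End}(\pi_p^{J_p})$. By continuity and compactness, we can therefore use a combination of finitely many fixed test functions with bounded coefficients.

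At $w$, fix $v_1$ with $\hat v_1\in C_c^\infty(\C^\times)$ and $v_1(0)=1$. Put $\beta(t)=|t|^{1+i\la}\hat v_1(t)$, and define $\kappa$ by
\[
\iint\kappa(x_1,x_2,y)\,e(\xi_1x_1+\xi_2x_2)\,dx_1dx_2=W_v(\xi_1)W_v(-\xi_2)\,\beta(\xi_1\xi_2/y).
\]
The factors $|\xi_1\xi_2|^{\pm i\la}$ cancel. Hence $\kappa=|y|^{-i\la}\kappa_0$, where $\kappa_0$ is uniformly Schwartz and has $|y|\sim1$ on its support.

Put $\Lambda(W)=(\pi_\la(\iota)W)(1)$. Since $a(\xi_1)\iota=\iota\,a(1/\xi_1)$ in $G$,
\[
\bigl(\pi_\la(\iota\,a(y))W\bigr)(\xi_1)=\Lambda\bigl(t\mapsto W(ty/\xi_1)\bigr).
\]
For $W\in C_c^\infty(\C^\times)$, the substitution $\xi_2=ty/\xi_1$ then gives
\begin{equation}\label{exact}
\iiint\kappa(x_1,x_2,y)\,\pi_\la\bigl(n(x_1)\iota\,a(y)n(x_2)\bigr)W\,dx_1dx_2\,d^\times y=\Lambda(\beta)\,(W,W_v)\,W_v.
\end{equation}
By density this holds for all $W$.

If $x=z\,n(x_1)\iota\,a(y)n(x_2)$ with $z\in\C^\times$, then $c(x)=zy$ and $\det x=-z^2y$, so $|y|=|c(x)^2/\det x|$. The diagonal entries of $x$ are $c(x)x_1$ and $c(x)x_2$. Multiplying $\kappa$ by a bump function of $z$, and dividing by the Jacobian, which is a power of $|y|$, gives a function of the required form.

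It remains to estimate $\cJ=\Lambda(\beta)$. We have $\pi_\la\cong\pi_{-\la}$, and $\beta$ is the Kirillov function of $v_1\in\pi_{-\la}$. Thus $\cJ$ is the oscillatory integral
\[
\cJ=\int_\C|x|^{-2+2i\la}v_1(1/x)\,e(-x)\,dx.
\]
The phase has a single critical point, $x=\la/2\pi$, which is nondegenerate. The dyadic ranges away from it contribute a negligible amount in total, by integration by parts. After the substitution $x\mapsto\la x$, stationary phase in two real variables gives $|\cJ|\sim\la^{-1}$.
\end{proof}

\subsection{The theta identity}
We use the Weil representation $r$ of $\GL(2,\A)$ on $\cS(D_\A\times\A^\times)$, as in \cite{Wal85} and \cite[Chap.~2]{YZZ}. The group $\SL(2,\A)$ acts on $\Phi(\cdot,u)$ by the Weil representation $r_u$ of the quadratic form $u\nrd$, and
\[
r(\operatorname{diag}(1,a))\Phi(x,u)=|a|_\A^{-1}\Phi(x,u/a).
\]
Put
\[
\Theta(h;g_1,g_2)=\sum_{x\in D,\ u\in F^\times}r(h)\Phi\bigl(g_1^{-1}xg_2,\ u\nrd(g_1g_2^{-1})\bigr).
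\]
Its Whittaker coefficient in $h$ consists of the terms with $u\nrd(x)=1$. This is the automorphic kernel on $D^\times$ of the test function $x\mapsto r(h)\Phi(x,\nrd(x)^{-1})$.

We take $\Phi_p$ to be the characteristic function of $M_2(\mathcal O_p)\times\mathcal O_p^\times$ for $p\notin S$. Let $f$ belong to the Jacquet--Langlands transfer $\pi'$ of $\pi$, and be spherical outside $S$. By Shimizu's theorem \cite{Shi,Wal85}, the function
\[
\int_{[\GL(2)]}\Theta(h;g_1,g_2)\overline{f(h)}\,dh
\]
lies in $\pi\otimes\bar\pi$, and the lift of $\bar\pi\otimes\pi$ in the other direction lies in $\pi'$. By \eqref{inner} and the description of the Whittaker coefficient, this function is a constant times $L^S(1,\Ad\pi')$ times the kernel of the operator
\[
\int_{D_S^\times}\int_{F_S^\times}|y|_\A\,\Phi_S\bigl(x,y/\nrd(x)\bigr)\overline{W_f(a(y))}\,\pi(x)\,d^\times y\,d^\times x.
\]
Here the operator acts on the vectors of $\pi$ that are spherical outside $S$.

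With $\rho=\prod_{p\in S}\rho_p$, we now choose
\[
W_f(a(y))=|y_w|^{-i\la}\rho(y),\qquad\Phi_S(x,u)=k(x)\,W_f\bigl(a(u\nrd(x))\bigr).
\]
By \eqref{kir}, $f$ is standard with $T=\la$. The integral over $y$ is a positive constant times $k(x)$. So Lemma \ref{rankone} and \eqref{edge} give
\begin{equation}\label{identity}
\psi_v(g)^2=\gamma\int_{[\GL(2)]}\Theta(h;g,g)\overline{f(h)}\,dh,\qquad|\gamma|\lesssim_\e\la^{1+\e}.
\end{equation}
The powers of the determinant cancel in $\Phi_S$:
\begin{equation}\label{Phi}
\Phi_S(x,u)=|c(x)|^{-2i\la}\,|u_w|^{-i\la}\,k_0(x)\rho(u\nrd(x)).
\end{equation}
The only oscillation in $x$ is through $c(x)$, which does not change when a scalar is added to $x$. This is why the unary theta series below will not depend on $\la$.

\subsection{Ternary theta lifts}
Let $D^0$ be the space of elements of trace zero. Fix an $S$-unit $u$. Let $\varphi=\otimes\varphi_p\in\cS(D^0_\A)$ be the characteristic function of the standard lattice outside $S$. For a smooth function $U$ on $[\bG]/J$, define a function on the metaplectic cover of $\SL(2,\A)$ by
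\[
\theta_\varphi(U)(h)=\int_{[\bG]}U(g)\sum_{\alpha\in D^0}r_u(h)\varphi(g^{-1}\alpha g)\,dg.
\]
Suppose that $U$ lies in an infinite-dimensional automorphic representation $\sigma$. Then the lift is cuspidal, and lifts from distinct $\sigma$ are orthogonal. The Rallis inner product formula \cite{Wal91,GQT,Nel} states that
\begin{equation}\label{rallis}
\|\theta_\varphi(U)\|_2^2=c\,L^S(\tfrac12,\sigma)\int_{\bG(F_S)}\prod_{p\in S}b_p(g_p)\,\langle\sigma(g)U,U\rangle\,dg.
\end{equation}
Here $c$ does not depend on $\sigma$, and
\[
b_p(g)=\int_{D_p^0}\varphi_p(g^{-1}\alpha g)\overline{\varphi_p(\alpha)}\,d\alpha.
\]

\begin{lemma}\label{ternary}
Suppose that $\varphi_p$ lies in a bounded set for $p\in S\setminus\{w\}$, and that $|\varphi_w(\alpha)|\le(1+|\alpha|)^{-10}$. If $U$ is as in Lemma \ref{spectrum}, then
\[
\|\theta_\varphi(\overline U)\|_2^2\lesssim_\e\la^{-2+\e}\fL(\la)\|U\|_2^2.
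\]
\end{lemma}

\begin{proof}
By orthogonality, we may consider one $\sigma$ at a time. We have $|L^S(\frac12,\sigma)|\lesssim\fL(\la)$, so it remains to bound the operator defined by each $b_p$ on the relevant vectors. This is trivial when $\bG(F_p)$ is compact.

At a split finite place, the Cartan double coset of $a(y)$, with $|y|_p\ge1$, has volume $O(|y|_p)$. On it we have $b_p\lesssim|y|_p^{-1}$, and the matrix coefficients of $J_p$-fixed unit vectors are $O(|y|_p^{-1/5})$. So these places contribute $O(1)$.

At $w$, the hypothesis gives
\begin{equation}\label{decay}
|b_w(k\,a(y)k')|\lesssim|y|^{-2}\qquad(k,k'\in K,\ |y|\ge1).
\end{equation}
The derivatives of $b_w$ obey the same bound, with constants depending on $\varphi_w$. So $b_w$ is a Harish-Chandra Schwartz function. It is also positive definite. By the Plancherel theorem and continuity, it acts on each unitary principal series by a nonnegative operator. The norm of that operator is at most its trace $\tau(m,t)$, and
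\[
\sum_m\int\tau(m,t)\,|m/2+it|^2\,dt\lesssim b_w(1)\lesssim1.
\]
The character formula for the principal series reads
\[
\tau(m,t)=\int_{\C^\times}\Bigl(\frac y{|y|}\Bigr)^m|y|^{2it}\Bigl(|y|\int_K\int_\C b_w(k^{-1}a(y)n(x)k)\,dx\,dk\Bigr)d^\times y.
\]
By \eqref{decay}, the last bracket is $O((|y|+|y|^{-1})^{-1})$. Hence $\partial_t^j\tau\lesssim_j1$ for every $j$. On the unit interval of $t$ around the parameter of $\sigma$, the function $\tau$ has $L^1$-norm $O(\la^{-2})$. Interpolating between these two bounds gives $\tau\lesssim_\e\la^{-2+\e}$ there.
\end{proof}

\subsection{Proof of Theorem \ref{thm:theta}}
We integrate \eqref{identity} against $\overline U$, with $U$ as in Lemma \ref{spectrum}. Write $h=h_1\operatorname{diag}(1,a)$, where $h_1\in[\SL(2)]$ and $a\in\A^\times/F^\times$. The function $\Phi$ has compact support in its second variable. We may therefore restrict $a$ to a fixed compact set of ideles that are units outside $S$, and $u$ to a fixed finite set of $S$-units.

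The decomposition $D=F\oplus D^0$ is orthogonal. At the infinite places we expand \eqref{Phi} in Hermite functions of the scalar variable, and at the finite places we use a finite expansion. This gives
\[
\Phi(t+\alpha,u/a)=\sum_{j\ge1}\phi_j(t)\varphi_j(\alpha).
\]
The $\phi_j\in\cS(\A)$ are fixed, and their seminorms grow polynomially in $j$. Each $\varphi_j$ is $O_N(j^{-N})$ times a function as in Lemma \ref{ternary}. The unary theta series $\theta_j(h_1)=\sum_{t\in F}r_u(h_1)\phi_j(t)$ satisfies $|\theta_j|\lesssim j^{O(1)}\htt^{1/4}$, as one sees on a Siegel domain.

Thus $\int\Theta(h;g,g)\overline{U(g)}\,dg$ is $|a|_\A^{-1}$ times the sum over $u$ and $j$ of $\theta_j(h_1)\,\theta_{\varphi_j}(\overline U)(h_1)$. By Cauchy--Schwarz and Lemmas \ref{cusp} and \ref{ternary},
\[
\|U\|_2^2=\langle\psi_v^2,U\rangle\lesssim\la^{1+\e}\Bigl(\int|f|^2\htt^{1/2}\Bigr)^{1/2}\la^{-1+\e}\fL(\la)^{1/2}\|U\|_2\lesssim\la^{3\e}\fL(\la)^{1/2}\|U\|_2.
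\]
Together with Lemma \ref{spectrum}, this proves
\begin{equation}\label{single}
\|\psi_v\|_4^4\lesssim_\e\la^\e\fL(\la).
\end{equation}

Now let $v$ lie in any bounded subset of $\cS(\C)$. Decompose it smoothly as $v=\sum_{j\in\mathbb Z}v_j$, with $\hat v_j$ supported where $|y|\sim2^j$. By \eqref{line}, the Fourier transforms of $2^{|j|}\pi_\la(a(2^j))v_j$ form a bounded subset of $C_c^\infty(\C^\times)$. The $L^4$-norm is invariant under right translation, so \eqref{single} holds for $v$.

Finally, let $h_j$ be the Hermite functions on $\C$, and put $c_j=\sup_{v\in\cB}|\langle v,h_j\rangle|$. The $c_j$ decrease rapidly, so $\{j^2c_jh_j\}$ is bounded in $\cS(\C)$. Since $\psi_\cB^*\le\sum_jc_j|\psi_{h_j}|$, the theorem follows from \eqref{single}. \qed

\section{The Weyl bound}\label{sec:weyl}

In this section we prove Theorem \ref{thm:weyl}. We may assume that $T=|\nu|$ is large, where $\nu=\nu_\sigma$, and that $\sigma$ is unramified outside $S$. Fix a small $\e>0$ and put
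\[
Q=T^{\frac13-\e},\qquad N_1=T^{\frac13},\qquad N_2=T^{\frac13+\e},\qquad\tau_1=T,\qquad\tau_2=-\frac{\nu^2}{4\pi^2T}.
\]

\subsection{The Rankin--Selberg period}
For $\phi\in\cS(\A^2)$, put $\phi^\sharp(a,b)=\int\phi(a,x)e(-bx)\,dx$. The symplectic Fourier transform $\tilde\phi$ is given by $\tilde\phi^\sharp(a,b)=\phi^\sharp(b,a)$. Let $E_\phi(g)$ be the value at $s=\frac12$ of the Eisenstein series
\[
\int_{\A^\times/F^\times}\sum_{u\in F^2\setminus\{0\}}\phi(zug)\,|z^2\det g|_\A^s\,d^\times z.
\]
If $\phi(0)=\tilde\phi(0)=0$, then Poisson summation gives
\begin{equation}\label{afe}
E_\phi(g)=\sum_{\ell=Fu}\ \int_{z\in\A^\times,\ |z^2\det g|_\A\ge1}(\phi+\tilde\phi)(zug)\,|z^2\det g|_\A^{1/2}\,d^\times z.
\end{equation}

Take factorizable $\phi_1,\phi_2$ equal to $1_{\mathcal O_p^2}$ outside $S$, and a standard $f\in\sigma$. The Rankin--Selberg identity \cite{Jac} states that
\begin{equation}\label{rs}
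\int_{[\PGL(2)]}\bar f\,E_{\phi_1}E_{\phi_2}=c\,L^S(\tfrac12,\sigma)^2\prod_{p\in S}I_p,
\end{equation}
where $c>0$ is constant and
\[
I_p=\int_{F_p}\Bigl(\int\phi_{2,p}(zx,z)|z|_p\,d^\times z\Bigr)\int\bigl(\overline{W_{f,p}}\,W_{1,p}\bigr)(a(y)\bar n(x))\,|y|_p^{-1/2}\,d^\times y\,dx.
\]
Here $|\cdot|_w=|\cdot|^2$, and the Whittaker function of $E_{\phi_1}$ has local factors
\[
W_{1,p}(a(y))=|y|_p^{1/2}\int\phi_{1,p}^\sharp(zy,1/z)\,d^\times z.
\]

For $p\in S\setminus\{w\}$, take $\phi_{1,p}^\sharp(a,b)=|ab|_p^{-1/2}\rho_p(ab)\rho_p(b)$. Then $W_{1,p}(a(y))$ is a positive multiple of $\rho_p(y)$. Let $\phi_{2,p}\ge0$ be a fixed bump function on a small neighborhood of $(0,1)$. The level of $f$ is bounded and there are finitely many possible real components, so $|I_p|\gtrsim1$.

At $w$, fix a nonnegative $\beta\in C_c^\infty(\C)$ that equals $1$ near $0$. Fix also a nonzero, nonnegative $\eta\in C_c^\infty(\R_{>0})$ with $\eta(r)=\eta(1/r)$. For $i=1,2$, define $\varphi_i\in\cS(\C^2)$ by
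\[
\varphi_i^\sharp(a,b)=N_i^{-1}\beta\Bigl(\frac{ab-\tau_i}{N_i}\Bigr)\eta(|a/b|).
\]
We take $\phi_{1,w}=\varphi_1$ and $\phi_{2,w}(u_1,u_2)=\varphi_2(u_2,u_1)$. Both are even, vanish at $0$, and equal their symplectic Fourier transforms. With $x=u_2/u_1$, Fourier inversion gives
\begin{equation}\label{chirp}
\varphi_i(u_1,u_2)=\frac{N_i}{|u_1|^2}\,e(\tau_ix)\int\beta(y)\,\eta\Bigl(\frac{|u_1|^2}{|\tau_i+N_iy|}\Bigr)e(N_ixy)\,dy.
\end{equation}
The Kirillov function of $W_{1,w}$ is a constant multiple of
\[
W(y)=|y|\,N_1^{-1}\beta\bigl((y-T)/N_1\bigr).
\]
We let $f$ be the standard vector with this same Kirillov function at $w$.

\begin{lemma}\label{local}
We have $|I_w|\sim(TN_2)^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{chirp}, $I_w$ is a constant multiple of $\int N_2\,\hat\beta(-N_2x)\,\mathcal G(x)\,dx$, where
\[
\mathcal G(x)=e(\tau_2x)\int\bigl(\overline{W_{f,w}}\,W_{1,w}\bigr)(a(y)\bar n(x))\,|y|^{-1}\,d^\times y.
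\]
Differentiating $\mathcal G$ applies $\mathsf f-2\pi i\tau_2$ to $W_{f,w}$, or $\mathsf f$ to $W_{1,w}$, or one of the antiholomorphic analogues.

On the support of $W$ we have $\nu^2(1/y-1/T)=O(N_1)$. Also, the operator $y^{-1}(y\partial_y-\frac12)^2$ costs $O(T/N_1^2)=O(N_1)$. So by \eqref{kir}, with parameters $\nu$ and $0$ respectively, each of these operators maps a bump function adapted to $|y-T|\lesssim N_1$ to $O(N_1)$ times another one.

In a tempered representation, $|W'(a(y))|$ is uniformly bounded by $\min(1,|y|^{3/4})$ times a fixed Sobolev norm of $W'$; see \cite[\S3.2]{MV}. Hence the derivatives of $\mathcal G$ of order $k$ are $O_k(T^C(1+|x|)^CN_1^k)$, with $C$ independent of $k$. Since $\beta=1$ near $0$, the function $\hat\beta$ has integral one and all its higher moments vanish. Taylor's formula shows that our integral is
\[
N_2^{-1}\mathcal G(0)+O_k\bigl(T^C(N_1/N_2)^k\bigr).
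\]
Finally, $\mathcal G(0)\sim T^{-1}$.
\end{proof}

\subsection{Decomposing the Eisenstein series}
For a line $\ell=Fu$, write $(u_1,u_2)$ for the component of $ug$ at $w$. It contributes to $E_{\phi_1}$ only if $u_1\ne0$. In that case put
\[
x_\ell=u_2/u_1,\qquad h_\ell=H_\ell(g)/(1+|x_\ell|^2).
\]
For distinct lines $Fu$ and $Fu'$, the product formula for $\det(u,u')$ gives
\begin{equation}\label{spacing}
|x_\ell-x_{\ell'}|^2\,h_\ell h_{\ell'}\ge1,\qquad H_\ell H_{\ell'}\ge1.
\end{equation}

We insert \eqref{chirp} into \eqref{afe}. We rescale $z_w$ by $u_1$, and the other components of $z$ by the local norms of $ug$. The term of $\ell$ becomes
\[
N_1h_\ell^{-1}\,e(\tau_1x_\ell)\,B_\ell(h_\ell/T,\,N_1x_\ell),
\]
where $B_\ell$ does not depend on $g_w$. It satisfies
\begin{equation}\label{amp}
(r\partial_r)^j\nabla_x^kB_\ell(r,x)\lesssim_{j,k,a,A}r^{-a}(1+|x|)^{-A}\qquad\text{for all }a,A>0.
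\end{equation}
To see this, let $z^w$ be the part of $z$ away from $w$. The integral over $z_w$ is a smooth function of $(r/|z^w|_\A,x)$. It is uniformly Schwartz in $x$, and it vanishes unless $|z^w|_\A\gtrsim r$. What remains is at most $r^{-a}$ times a convergent Tate integral at $1+a$.

We now cut off smoothly to $|x_\ell|\le1/Q$ and $h_\ell\le T^{1+\e}$. By \eqref{amp}, the error is negligible times $\sum_\ell H_\ell^{-3}\lesssim\htt^{3/2}$. A smooth dyadic partition in $h_\ell$ writes the rest as $\sum_RP_{1,R}$, where
\begin{equation}\label{range}
R\lesssim T^{1+\e}/Q,\qquad\text{and $P_{1,R}$ involves only lines with }h_\ell\sim QR,\quad|x_\ell|\le1/Q.
\end{equation}
Exchanging the two coordinates at $w$ gives a similar decomposition of $E_{\phi_2}$ into pieces $P_{2,R}$.

A line cannot occur in both $P_{1,R_1}(g)$ and $P_{2,R_2}(g)$. So, by \eqref{spacing}, their product vanishes unless
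\begin{equation}\label{pairs}
Q^2R_1R_2\gtrsim1.
\end{equation}
This leaves $O(\log^2T)$ pairs, all with $R_i\ge T^{-2}$. For these, each term of $P_{i,R_i}$ is $O(T^{O(\e)}R_i^{-1})$. Moreover, the points $Qx_\ell$ that occur in $P_{i,R_i}$ lie in the unit disc, and their mutual distances are $\gtrsim1/R_i$.

\subsection{Counting}

\begin{lemma}\label{count}
For each of these pairs, $\|P_{1,R_1}P_{2,R_2}\|_{L^2([\PGL(2)])}\lesssim T^{O(\e)}$.
\end{lemma}

\begin{proof}
We begin with two estimates for $P=P_{1,R}$ when $R\ge1$. By symmetry, their analogues hold for $P_{2,R}$. Fix $g$, and put $X_\ell=Qx_\ell(g)$. Let $(y,c)$ range over a small fixed neighborhood of $(1,0)$ in $\C^2$. Right translation by
\[
m(y,c)=\begin{pmatrix}y&0\\Qc&1\end{pmatrix}\in G
\]
replaces $X_\ell$ by $X_\ell/(y+cX_\ell)$, and $h_\ell$ by $h_\ell|y+cX_\ell|^2/|y|$. Therefore
\[
P(g\,m(y,c))=\sum_\ell A_\ell(y,c)\,e\Bigl(\frac{\tau_1}Q\cdot\frac{X_\ell}{y+cX_\ell}\Bigr).
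\]
By \eqref{amp}, every derivative of $A_\ell$ is $O(T^{C\e}R^{-1})$, with $C$ absolute. The points that occur satisfy $|X_\ell|\le2$ and have mutual distances $\gtrsim1/R$. By \eqref{range}, $|\tau_1|/Q\gtrsim T^{-\e}R$. Put $\delta=T^{2\e}/R$.

First we average $|P(g\,a(y))|^2$ against a fixed bump function $\chi(y)$ supported near $1$. Pairs with $|X_1-X_2|>\delta$ are negligible, and $O(T^{O(\e)}R^2)$ pairs remain. Hence
\begin{equation}\label{L2}
\int|P(g\,a(y))|^2\chi(y)\,dy\lesssim T^{O(\e)}\qquad\text{for every }g.
\end{equation}

Next we average $|P|^4$ smoothly in $(y,c)$. This is Fefferman's biorthogonality argument \cite{Fef} for the complex parabola. The sum $X_1/(y+cX_1)+X_2/(y+cX_2)$ is a holomorphic function of $(y,c)$ and of $(s_1,s_2)=(X_1+X_2,X_1X_2)$. Its gradient in $(y,c)$ at $(1,0)$ is $(-s_1,2s_2-s_1^2)$. This is bi-Lipschitz in $(s_1,s_2)$ on bounded sets, and the same is true for nearby $(y,c)$. By nonstationary phase, a quadruple is negligible unless
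\[
|X_1+X_2-X_3-X_4|+|X_1X_2-X_3X_4|\le\delta.
\]
This condition implies $|X_1-X_3||X_1-X_4|\lesssim\delta$. There are $O(R^2)$ choices of $X_1$. A dyadic decomposition of $|X_1-X_3|$ leaves $O(R^2+\delta^2R^4\log T)$ choices of $(X_3,X_4)$. There are then $O(\delta^2R^2)$ choices of $X_2$. The total is $O(T^{O(\e)}R^4)$. Integrating over $g$ and using the invariance of the measure, we obtain
\begin{equation}\label{L4}
\|P\|_4\lesssim T^{O(\e)}.
\end{equation}

If $R_1,R_2\ge1$, the lemma follows from \eqref{L4}. By symmetry, we may now assume that $R_2<1$ and $R_2\le R_1$. Then $P_{2,R_2}$ has $O(1)$ terms.

For a large constant $C$, let $\mathcal E$ be the set of $g$ for which some line has $H_\ell(g)\le CQR_2$ and $|u_1/u_2|\le C/Q$. Right translation by $a(Q)$ carries $\mathcal E$ into $\{\htt\gtrsim R_2^{-2}\}$, so $\mathcal E$ has volume $O(R_2^2)$. If $m=a(y)$ with $y\in\operatorname{supp}\chi$, or $m=n(b)$ with $|b|\le1$, then
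\begin{equation}\label{small}
|P_{2,R_2}(gm)|\lesssim T^{O(\e)}R_2^{-1}1_{\mathcal E}(g).
\end{equation}
If $R_1\ge1$, we average over $a(y)$ and combine \eqref{small} with \eqref{L2}.

If $R_1<1$, we average over $n(b)$ instead. This fixes $h_\ell$ and replaces $x_\ell$ by $x_\ell+b$. By \eqref{pairs}, $QR_1\gtrsim1$. So, by \eqref{spacing}, there are $O(Q^2R_1^2)$ lines with $h_\ell\sim QR_1$ and $|x_\ell|\le2$. Each of them occurs in $P_{1,R_1}(g\,n(b))$ for a set of $b$ of measure $O(Q^{-2})$, and $O(1)$ lines occur for each $b$. Therefore
\[
\int_{|b|\le1}|P_{1,R_1}(g\,n(b))|^2\,db\lesssim T^{O(\e)},
\]
and \eqref{small} again completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
In \eqref{rs}, we replace each Eisenstein series by the sum of its pieces. By \eqref{amp} with $a=2$, each series and each truncated series is $O(T^{O(1)}\htt^{3/2})$. The error is therefore negligible times $\int|f|\htt^3$. This integral is $T^{O(1)}$, by Cauchy--Schwarz and the proof of Lemma \ref{cusp} with $b=6$.

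Lemmas \ref{cusp}, \ref{local} and \ref{count} now give
\[
\frac{|L^S(\frac12,\sigma)|^2}{TN_2}\lesssim1+\|f\|_2\sum_{R_1,R_2}\|P_{1,R_1}P_{2,R_2}\|_2\lesssim T^{O(\e)}.
\]
Since $TN_2=T^{\frac43+\e}$ and the finite Euler factors in $S$ are bounded, we conclude that $L(\frac12,\sigma)\lesssim T^{\frac23+O(\e)}$.
\end{proof}

\end{document}
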